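# Speed selection and logarithmic delay of coherent and chaotic fronts in the complex Ginzburg–Landau equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We locate the fronts generated by localised initial data in the equation $(*)$ $A_t=(1+i\alpha)\Delta A+A-(1+i\beta)|A|^2A$, $x\in\mathbb R^N$. For $N=1,2$ the real parameters $\alpha,\beta$ are arbitrary, so the regimes in which chaotic fronts are observed are included. Unlike earlier selection theorems, ours uses neither a comparison principle nor the existence or stability of a travelling front. The main result is that, for generic data and almost every direction, the front lies within bounded distance of $\sqrt{1+\alpha^2}\,\big(2t-\frac{N+2}{2}\ln t\big)$ and has a universal leading edge, whose shift and phase we identify. For small data we give an explicit condition under which this holds in all directions. When $|\beta|\le\sqrt3$ we also prove convergence to a coherent front of $(*)$.

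## 1 Introduction and main results

Fix $\alpha,\beta\in\mathbb R$ and an integer $N\ge1$, and put
$$D=1+i\alpha,\qquad c=2|D|,\qquad \lambda=1/|D|,\qquad \nu=\lambda(1-i\alpha),\qquad n=(N+2)/2 .$$
Let $\mathcal F$ be the Banach space of continuous functions $A_0:\mathbb R^N\to\mathbb C$ for which $(1+|x|)^pe^{\lambda|x|}|A_0(x)|$ tends to $0$ at infinity, normed by the supremum of this quantity. Here $p=\frac{N+3}2+\frac1{20}$. Compactly supported functions are dense in $\mathcal F$.

Our aim is to find, for $A_0\in\mathcal F$, the front along which the solution of
$$A_t=D\Delta A+A-(1+i\beta)|A|^2A,\qquad A(0,x)=A_0(x),\quad x\in\mathbb R^N,\tag{1}$$
invades the unstable state $A=0$. The only restriction on the parameters is

**(H)** either $N\le2$, or $N\ge3$ and $(N-2)|\alpha|<2\sqrt{N-1}$.

It guarantees that the solution is global and bounded. For a threshold $\theta>0$ and a direction $\omega\in S^{N-1}$, the position of the front is
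$$X_\theta(t,\omega)=\sup\{r\ge0:\ |A(t,r\omega)|\ge\theta\},\qquad \sup\emptyset=0 .$$

For positive solutions of Fisher–KPP equations this position is known. Bramson [9] found the delay $\frac32\ln t$, Gärtner [17] found the coefficient $\frac{N+2}2$ in $\mathbb R^N$, and convergence to a travelling front in each direction was proved in [22]. The delay persists for a nonlocal equation [8], but that proof still rests on positivity.

Equation (1) has no order structure, and in a large part of the $(\alpha,\beta)$-plane its solutions are observed to be chaotic in space and time [1]. The marginal stability conjecture [12, 23] predicts that it nevertheless selects the linear spreading speed $c$. Simulations show that the chaos can reach the front itself, which is then called incoherent [21, 23]. Storm, Spruijt, Ebert and van Saarloos [26] predicted by formal asymptotics that even such fronts obey Bramson's law, together with a matching law for the phase.

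Rigorous results are much more limited. Upper bounds for the speed were obtained by Collet and Eckmann [11] for the Swift–Hohenberg equation, and by Ebert, Spruijt and van Saarloos [14] for a class containing (1). Local stability of fronts for $\alpha=\beta=0$ goes back to [10, 15]. Selection without a comparison principle was proved by Avery and Scheel [6] and Avery [3] for rigid pulled fronts, and by Avery, Carter and de Rijk [4] for pushed pattern-forming fronts. These three works start from a coherent front with suitable spectral properties and treat data close to it, so they do not reach incoherent invasion. The survey [5] lists selection in (1) as open even for $\alpha=\beta=0$.

To state our first theorem, we introduce the number
$$M(\omega)=M(A_0,\omega)=\lim_{t\to\infty}e^{-i\alpha t}\int_{\mathbb R^N}(x\cdot\omega-ct)\,e^{\nu(x\cdot\omega-ct)}A(t,x)\,dx .\tag{2}$$
By Theorem 2 below, this limit exists and is generically nonzero. Set $\mu=M/\big(D(4\pi D)^{N/2}\big)$, with the principal branch of the power. Where $M(\omega)\neq0$, define
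$$m(t,\omega)=ct-\frac n\lambda\ln t+\frac1\lambda\ln|\mu(\omega)|,\qquad \phi(t,\omega)=\alpha t-\alpha n\ln t+\alpha\ln|\mu(\omega)|+\arg\mu(\omega).\tag{3}$$

**Theorem 1.** *Assume* **(H)**, *let $A_0\in\mathcal F$, and let $\Sigma\subset S^{N-1}$ be a closed set on which $M$ does not vanish. There are $C,\gamma>0$ such that, for all large $t$ and all $\omega\in\Sigma$,*
$$\Big|e^{\nu z-i\phi(t,\omega)}A\big(t,(m(t,\omega)+z)\omega+y\big)-z\Big|\le C\tag{4}$$
*whenever $0\le z\le t^\gamma$, $y\perp\omega$ and $|y|\le t^\gamma$.*

For small $\theta$, let $z_\theta$ be the larger root of $ze^{-\lambda z}=\theta$.

**Corollary 1.** *Under the assumptions of Theorem 1 the following holds.*

*A. There is $C>0$ such that, for every sufficiently small $\theta>0$, all large $t$ and all $\omega\in\Sigma$,*
$$|X_\theta(t,\omega)-m(t,\omega)-z_\theta|\le C/z_\theta .\tag{5}$$

*B. For every $\theta>0$, all large $t$ and all $\omega\in S^{N-1}$,*
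$$X_\theta(t,\omega)\le ct-\frac n\lambda\ln t+\frac1\lambda\ln\big(|\mu(\omega)|+t^{-\gamma}\big)+C_\theta .\tag{6}$$

Thus, for small $\theta$, the Bramson–Gärtner law $X_\theta=ct-\frac n\lambda\ln t+O(1)$ holds in the direction $\omega$ if and only if $M(\omega)\ne0$. The next result shows that this is the typical case.

**Theorem 2.** *Assume* **(H)**.

*A. The limit (2) exists and is continuous on $\mathcal F\times S^{N-1}$.*

*B. For each $\epsilon>0$, the data for which $\{\omega:M(A_0,\omega)=0\}$ has measure less than $\epsilon$ form an open dense subset of $\mathcal F$. In particular, for $N=1$ (with counting measure) an open dense set of data has $M(\pm1)\neq0$. For $N\ge2$, a residual set of data has $M\ne0$ on an open set of directions of full measure.*

*C. If $\varphi$ is continuous and compactly supported, then, uniformly in $\omega$,*
$$M(\varepsilon\varphi,\omega)=\frac{\varepsilon\ln(1/\varepsilon)}{\lambda}\Big(\int e^{\nu x\cdot\omega}\varphi(x)\,dx+o(1)\Big),\qquad\varepsilon\to0+.\tag{7}$$

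**Remark 1.** The function $M$ can vanish for nonzero data. If $N\ge2$ and $A_0$ is odd in $x_N$, it vanishes on $\{\omega_N=0\}$. If $\alpha=\beta=0$, it is real and odd on real data, so it vanishes somewhere on every real path from $A_0$ to $-A_0$. In such directions we prove only (6).

The bounded error in (4) leaves room for persistent fluctuations of the front. For moderate $\beta$ these do not occur.

**Theorem 3.** *Assume* **(H)** *and $|\beta|\le\sqrt3$. There is a bounded function $\Phi:\mathbb R\to\mathbb C$, depending only on $\alpha,\beta$, such that $e^{i\alpha t}\Phi(x\cdot\omega-ct)$ solves the equation in (1) and $\Phi(z)=e^{-\nu z}(z+O(1))$ as $z\to+\infty$. For all $A_0$ and $\Sigma$ as in Theorem 1,*
$$e^{-i\phi(t,\omega)}A(t,m(t,\omega)\omega+w)\to\Phi(w\cdot\omega),\qquad t\to\infty,$$
*locally uniformly in $w\in\mathbb R^N$ and uniformly in $\omega\in\Sigma$.*

As an illustration, take $N=2$ and any $\alpha,\beta$, for instance in the regime of defect turbulence. Let $\varphi\ge0$, $\varphi\not\equiv0$, be supported in the unit disc. Since $|\operatorname{Im}\nu|<1$, the integral in (7) has positive real part. Hence, for small $\varepsilon$ and $\theta$, the solution with datum $\varepsilon\varphi$ satisfies
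$$X_\theta(t,\omega)=2\sqrt{1+\alpha^2}\,(t-\ln t)+O(1)\qquad\text{uniformly in }\omega\in S^1 .$$

Our starting point is the work of Solar and Trofimchuk [25] on delayed monostable equations. They showed that exponential barriers survive the loss of the comparison principle when the reaction is dominated by its linearisation at $0$ [25, Theorem 3]. They also showed that the coefficient of the leading exponential is an invariant whose logarithm fixes the shift of the front [25, Section 4 and Theorem 1]. Here the barrier is (12) below, obtained from the weighted $L^2$ inequality of [14], and the coefficient is $M$.

Behind the front, [25] uses a contraction near the positive equilibrium. A turbulent wake offers nothing of the kind, and we use only its boundedness. In the weighted variable this makes the wake an absorbing wall, as in the treatment of Bramson's theorem in [19], but a wall of unknown and fluctuating structure. We estimate the decay away from it by the method of Nash and Schonbek [20, 24]. We then prove a Lipschitz estimate up to the wall by adapting the large-scale regularity iteration of homogenisation theory [2, 7].

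In summary, we prove the logarithmic laws of [26] for (1) and extend them to $\mathbb R^N$. We do not address the further $t^{-1/2}$ term predicted there, and we make no claim about the wake.

Sections 2 and 4 contain the auxiliary results. Theorem 2 is proved in Section 3, Theorem 1 and Corollary 1 in Section 5, and Theorem 3 in Section 6.

## 2 Exponential barriers: definition and properties

Constants may always depend on $\alpha,\beta,N$. We write $\|\cdot\|$ for the norm of $L^2(\mathbb R^N)$ and $\hat f(\xi)=\int e^{-i\xi\cdot w}f(w)\,dw$. For $\ell>0$ set
$$Q_\ell=(-\ell^2,0]\times(-\ell,\ell)^N,\qquad [V]_\ell=\ell^{-1}|Q_\ell|^{-1/2}\|V\|_{L^2(Q_\ell)} .$$
The kernel $\Gamma(t,w)=(4\pi Dt)^{-N/2}e^{-|w|^2/4Dt}$ and its derivatives obey Gaussian bounds. Solutions of $V_t=D\Delta V-H$ therefore satisfy the usual interior estimates for parabolic systems (cf. [16, Chapter 9]):

- **(I1)** if $|H|\le C_0|V|$ in $Q_1$, then $|V(0,0)|\le C(C_0)\|V\|_{L^2(Q_1)}$;
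- **(I2)** $|V(0,0)|\le C\ell[V]_\ell+C\ell^2\sup_{Q_\ell}|H|$;
- **(I3)** if $H=0$, then $|\partial_t^j\nabla^kV|\le C_{jk}\,\ell^{1-2j-k}[V]_\ell$ in $Q_{\ell/2}$.

The first lemma is essentially known [13, 18]. We include its short proof.

**Lemma 1.** *Under* **(H)** *the solution of (1) is global and $|A|\le K$, where $K$ depends only on an upper bound for $\|A_0\|_\infty$.*

*Proof.* Choose $r>\max\{N,2\}$ with $(r-2)|\alpha|<2\sqrt{r-1}$. Writing $\bar A\nabla A/|A|=\mathbf a+i\mathbf b$, we have
$$\operatorname{Re}\big(D\nabla A\cdot\nabla(|A|^{r-2}\bar A)\big)=|A|^{r-2}\big((r-1)|\mathbf a|^2+|\mathbf b|^2-\alpha(r-2)\,\mathbf a\cdot\mathbf b\big),$$
and this quadratic form is positive definite. Hence $I=\int e^{-|x-x_0|}|A|^r\,dx$ satisfies
$$I'\le CI-r\int e^{-|x-x_0|}|A|^{r+2}\,dx\le C-I .$$
So $A(t)$ is bounded in the uniformly local space $L^r_{ul}$.

For $\tau\le1$, convolution with $\Gamma(\tau)$ maps $L^r_{ul}$ to $L^\infty$ with norm at most $C\tau^{-N/2r}$. Let $B=1+\sup_{t\le T}\|A(t)\|_\infty$. Duhamel's formula on $[\max\{0,t-B^{-2}\},t]$, together with $|A|+|A|^3\le B^2|A|$, gives $B\le1+C\|A_0\|_\infty+CB^{N/r}$. As $N<r$, this bounds $B$ independently of $T$. ∎

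**Definition 1.** Given $\omega$, write $x=ct\omega+w$ and $w=z\omega+y$ with $y\perp\omega$. The *leading-edge variable* is $U(t,w)=e^{\nu z-i\alpha t}A(t,x)$.

We use $z$ as the first coordinate of $w$. Since $2D\nu=c$, $D\nu^2=\bar D$ and $c\nu=2\bar D$, we obtain
$$U_t=D\Delta U-F,\qquad F=F(U)=(1+i\beta)e^{-2\lambda z}|U|^2U .\tag{8}$$
By Lemma 1,
$$|U|\le Ke^{\lambda z},\qquad |F|\le C|U|,\qquad \operatorname{Re}(F\bar U)\ge0 .\tag{9}$$
Also $\int_{S^{N-1}}e^{-\lambda r(1-\sigma\cdot\omega)}d\sigma\le C(1+r)^{-(N-1)/2}$, so that
$$\|U(0)\|_\infty+\int(1+|w|)^{41/40}|U(0,w)|\,dw\le C\|A_0\|_{\mathcal F} .\tag{10}$$
Thus $U$ solves a linear equation with bounded potential and with datum in weighted $L^1\cap L^\infty$. This justifies the energy and moment identities below.

In this section and in Proposition 1, constants depend on $A_0$ only through an upper bound for
$$K_0=\sup_\omega\big(\|U(0)\|+\|U(0)\|_\infty\big),$$
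and they do not depend on $\omega$. We write $s=t+2$.

**Lemma 2.** *There are $C,k>0$ such that*
$$\tfrac{d}{dt}\|U\|^2\le-2\|\nabla U\|^2,\tag{11}$$
$$|U|\le C,\qquad |A(t,x)|\le Ce^{-\lambda(|x|-ct)},\tag{12}$$
$$|U|\mathbf 1_{z<0}+|F|\le Ce^{-k(|z|+|y|/\sqrt s)} .\tag{13}$$

*Proof.* Multiplying (8) by $\bar U$ gives (11). The bound $|U|\le C$ follows from (11) and (I1) for $t\ge1$, and from Duhamel's formula for $t\le1$. Applying it in the direction $x/|x|$ gives the second bound in (12).

Put $g=|x|-x\cdot\omega$ and $\Xi=|z|+g$. By (12), $|U|\le Ce^{-\lambda g}$. Combining this with (9) for $z<0$, and with $|F|\le Ce^{-2\lambda z}|U|$ for $z\ge0$, we bound the left side of (13) by $Ce^{-\lambda\Xi/2}$. Finally,
$$|y|^2=g(g+2ct+2z)\le2\Xi(\Xi+ct),$$
so $|z|+|y|/\sqrt s\le C(1+\Xi)$. ∎

The nonlinearity therefore acts only in a thin layer around $z=0$. Put $h(t)=\int(1+|z|)|F|\,dw$.

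**Lemma 3.** *Let $L=L_0\ln s$, with $L_0$ a sufficiently large constant. Then*
$$\|U\|_{L^2(z<L)}\le CL\|\nabla U\|+Cs^{-2n},\tag{14}$$
$$\int_t^{t+s}h\le Cs^{n/2-1/5}\|U(t)\|+Cs^{-1}.\tag{15}$$

*Proof.* By (13), $\|U\|_{L^2(z<-L)}\le Cs^{-3n}$ if $L_0$ is large. Poincaré's inequality in $z$ on $(-L-1,L)$ then gives (14).

Again by (13), the complement of the box $\{|z|\le L,\ |y|\le L\sqrt s\}$ contributes at most $Cs^{-2}$ to $h$. In the box we use $|F|\le C|U|$, the Cauchy–Schwarz inequality and (14). Absorbing the powers of $L$, we get
$$h\le Cs^{(N-1)/4+1/20}\|\nabla U\|+Cs^{-2}.$$
Integrating in time and using (11) gives (15). ∎

## 3 Proof of Theorem 2

For a function $f$, let $f^o(z,y)=f(z,y)-f(-z,y)$. We use repeatedly that
$$f-\mathbf 1_{z>0}f^o=f(-|z|,y),\qquad \widehat{f^o}(\xi)=-2i\int\sin(\xi_1z)e^{-i\xi'\cdot y}f\,dw,\tag{16}$$
where $\xi=(\xi_1,\xi')$. In particular $|\widehat{f^o}(\xi)|\le2|\xi|\int|z||f|$. Equation (8) gives
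$$\widehat{U^o}(t,\xi)=e^{-D|\xi|^2t}\widehat{U^o}(0,\xi)-\int_0^te^{-D|\xi|^2(t-\tau)}\widehat{F^o}(\tau,\xi)\,d\tau .\tag{17}$$

**Proposition 1.** *Let $\Lambda_0=1+\int|z||U(0,w)|\,dw$. Then*
$$\|U(t)\|\le C\Lambda_0s^{-n/2},\qquad \int_t^\infty h\le C\Lambda_0s^{-1/5},\qquad \int_0^\infty h\le C\Lambda_0^{1-1/(5n)} .\tag{18}$$
*Moreover, $\int U(t,w)\,dw\to0$ as $t\to\infty$.*

*Proof.* Set $\Lambda(t)=\Lambda_0+\int_0^th$. By (17), $|\widehat{U^o}(t,\xi)|\le2|\xi|\Lambda(t)$. Splitting the frequencies at $|\xi|=r$ and using (14) and (16), we find
$$\|U\|^2\le C_1(r^{-2}+L^2)\|\nabla U\|^2+Cr^{2n}\Lambda^2+Cs^{-4n}.$$
Take $r^{-2}=s/(2nC_1)$. Once $t$ exceeds a fixed constant we also have $C_1L^2\le s/(2n)$, and (11) yields
$$\tfrac d{dt}\|U\|^2\le-\frac{2n}s\|U\|^2+Cs^{-n-1}\Lambda^2 .$$
Since $\Lambda\ge1$ is nondecreasing and $\|U\|\le K_0$, it follows that $\|U(t)\|\le Cs^{-n/2}\Lambda(t)$ for all $t\ge0$.

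Inserting this in (15) gives $\Lambda(t+s)\le(1+Cs^{-1/5})\Lambda(t)$. Replacing $t$ by $t+s$ doubles $s$, so the product of these factors converges and $\Lambda\le C\Lambda_0$. The first two bounds in (18) follow.

For the third, let $t_0=\Lambda_0^{1/n}$. From (15) and $\|U\|\le K_0$ we get $\int_0^{t_0}h\le Ct_0^{n/2}=C\Lambda_0^{1/2}$. Add the second bound in (18) at $t=t_0$.

Finally, $\int U(t)\,dw$ has a limit $m_0$, because $h$ is integrable. Duhamel's formula and dominated convergence give $\hat U(t,\xi/\sqrt t)\to m_0e^{-D|\xi|^2}$ for each $\xi$. Since $t^{N/2}\|U(t)\|^2\to0$, Fatou's lemma forces $m_0=0$. ∎

*Proof of Theorem 2.* **A.** The expression under the limit in (2) is $\int zU(t)\,dw$, whose derivative is $-\int zF\,dw$. Hence
$$M=\int zU(0,w)\,dw-\int_0^\infty\!\!\int zF\,dw\,dt .\tag{19}$$
By (10) and (18), the tail $\int_T^\infty$ is $O(T^{-1/5})$, uniformly in $\omega$ and on bounded subsets of $\mathcal F$.

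The first term of (19) is continuous in $(A_0,\omega)$, by (10) and the density of compactly supported data. The integral over $[0,T]$ is continuous by (12), dominated convergence, and continuous dependence of $A$ on $A_0$ in $L^\infty$. This proves A.

**B.** If the zero set of $M(A_0,\cdot)$ has measure less than $\epsilon$, so does some open neighbourhood of it. On the compact complement, $M$ stays nonzero under small changes of $A_0$. This gives openness.

For density, fix $A_0$ and a continuous function $0\le\chi\le1$, $\chi\not\equiv0$, supported in $(1,2)$. Put
$$B_R(x)=R^{-p-1/20}e^{-\nu|x|}\chi(|x|/R),\qquad \eta_R=\int(x\cdot\omega)e^{\nu x\cdot\omega}B_R(x)\,dx .$$
Then $\|B_R\|_{\mathcal F}\to0$ as $R\to\infty$. The number $\eta_R$ does not depend on $\omega$, and Laplace's method on the sphere gives
$$\eta_R=R^{-1/10}\Big((2\pi/\nu)^{(N-1)/2}\int\chi(r)r^{(N+1)/2}dr+o(1)\Big).$$

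Let $\tilde A$ be the solution with datum $A_0+\delta B_R$, where $\delta\in\mathbb C$ and $|\delta|\le1$. Gronwall's inequality gives $\|\tilde A(t)-A(t)\|_\infty\le Ce^{C_2t-\lambda R}$. So for $t\le T:=\lambda R/(2C_2)$ we have $|\tilde F-F|\le Ce^{\lambda z-\lambda R/2}$. Interpolating between a small power of this bound and (13), we see that $\int_0^T\!\int|z||\tilde F-F|$ is exponentially small in $R$. By (19) and the tail estimate,
$$|M(A_0+\delta B_R,\omega)-M(A_0,\omega)-\delta\eta_R|\le CR^{-1/5}.$$
For each $\omega$, the values of $\delta$ for which $M(A_0+\delta B_R,\omega)=0$ therefore lie in a disc of radius $CR^{-1/10}$. By Fubini's theorem, there is $\delta$ for which the set of such $\omega$ has measure at most $CR^{-1/5}$. This proves density, and Baire's theorem gives the last assertion of B.

**C.** Let $\rho=\lambda^{-1}\ln(1/\varepsilon)$, and consider the translated datum $\varepsilon\varphi(x-\rho\omega)$. Its constant $K_0$ is bounded independently of $\varepsilon$ and $\omega$. In the direction $\omega$ it has $\Lambda_0\le C\rho$ and
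$$\int z\tilde U(0)\,dw=\varepsilon e^{\nu\rho}\Big(\rho\int e^{\nu x\cdot\omega}\varphi\,dx+O(1)\Big),\qquad |\varepsilon e^{\nu\rho}|=1 .$$
By (18) and (19), its limit $\tilde M$ differs from this number by $O(\rho^{1-1/(5n)})$. On the other hand, $\tilde U(t,w)=e^{\nu\rho}U(t,w-\rho\omega)$ and $\int U(t)\,dw\to0$. Hence $\tilde M=e^{\nu\rho}M(\varepsilon\varphi,\omega)$, which gives (7). ∎

## 4 Flatness lemma and persistence of the leading asymptotic term

This section is local. We show that a solution of (8) which is close to $\kappa z_+$ on one large cylinder remains so on all smaller ones, down to unit size. Here $z_+=\max\{z,0\}$, so $[z_+]_\ell\le1$.

For a solution of $V_t=D\Delta V-H$ in $Q_\ell$, define the *defect*
$$d_\ell=\ell^{-1}|Q_\ell|^{-1/2}\Big(\|V\|_{L^2(Q_{\ell/2}\cap\{z<0\})}+\ell^{1/2}\int|z|\,\big\|(H\mathbf 1_{Q_{\ell/2}})(\cdot,z,\cdot)\big\|_{L^2(dt\,dy)}dz\Big).$$
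It measures how far $V$ is from a solution of the linear Dirichlet problem in $\{z>0\}$.

**Lemma 4.** *There are $q\in(0,1/4)$ and $C$, depending only on $\alpha$ and $N$, with the following property. If $V_t=D\Delta V-H$ in $Q_{\ell_0}$ and $\ell_j=q^j\ell_0$, then for all $\kappa\in\mathbb C$ and $j\ge0$,*
$$[V-\kappa z_+]_{\ell_j}\le C\Big([V-\kappa z_+]_{\ell_0}+\sum_{i<j}d_{\ell_i}\Big).\tag{20}$$

*Proof.* Fix $\ell\le\ell_0$ and $\kappa$, and put $E=[V-\kappa z_+]_\ell$. Let $Z$ solve
$$Z_t=D\Delta Z-(H\mathbf 1_{Q_{\ell/2}})^o\quad\text{in }\mathbb R\times\mathbb R^N,\qquad Z=0\ \text{ for }t<-\ell^2/4 .$$
Take the space-time Fourier transform of the equation for $e^{-t/\ell^2}Z$. Its symbol has real part $\ell^{-2}+|\xi|^2$. By oddness, the transform in $z$ of the source carries a factor $\sin(\xi_1z)$, as in (16). Plancherel's and Minkowski's inequalities therefore give
$$\|Z\|_{L^2(Q_{\ell/2})}\le C\Big(\int\frac{\xi_1^2\,d\xi_1}{(\ell^{-2}+\xi_1^2)^2}\Big)^{1/2}\int|z|\,\big\|(H\mathbf 1_{Q_{\ell/2}})(\cdot,z,\cdot)\big\|_{L^2(dt\,dy)}dz .$$
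The first integral on the right equals $\pi\ell/2$.

The function $W=V^o-Z$ is odd in $z$ and solves $W_t=D\Delta W$ in $Q_{\ell/2}$. By (16) and the last estimate,
$$[V-\mathbf 1_{z>0}W]_{\ell/2}\le Cd_\ell,\qquad\text{hence}\qquad [W-\kappa z]_{\ell/2}\le C(E+d_\ell).$$
Put $\kappa'=W_z(0,0)$. By (I3) applied to $W-\kappa z$, we have $|\kappa'-\kappa|\le C(E+d_\ell)$, and $|W_z-\kappa'|\le Cq(E+d_\ell)$ in $Q_{q\ell}$. As $W=0$ on $\{z=0\}$, it follows that
$$[V-\kappa'z_+]_{q\ell}\le Cq(E+d_\ell)+Cq^{-n-1}d_\ell .$$

Fix $q$ with $Cq\le1/2$ and iterate, starting from $\kappa_0=\kappa$. We obtain numbers $\kappa_j$ such that $E_j=[V-\kappa_jz_+]_{\ell_j}$ satisfies
$$E_{j+1}\le E_j/2+Cd_{\ell_j},\qquad |\kappa_{j+1}-\kappa_j|\le C(E_j+d_{\ell_j}).$$
Thus $\sum_{i\le j}E_i\le2E_0+C\sum_{i<j}d_{\ell_i}$, and (20) follows. ∎

The defect is small for any dissipative term confined to a thin layer.

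**Lemma 5.** *Let $\ell\ge4$ and $1\le L\le\ell^{1/20}$. Suppose that $V_t=D\Delta V-H$ in $Q_\ell$, with $\operatorname{Re}(H\bar V)\ge0$ and $|H|\le C_0|V|$. Suppose also that, in $Q_{\ell/2}$, we have $|V|\le\epsilon$ for $z\le-L$ and $|H|\le\epsilon$ for $z\ge L$. Then*
$$d_\ell\le C(C_0)\big(\ell^{-1/3}[V]_\ell+\ell\epsilon\big).$$

*Proof.* Multiply the equation by $\psi^2\bar V$, where $\psi$ is a cut-off function equal to $1$ on $Q_{\ell/2}$ and vanishing near the parabolic boundary of $Q_\ell$. The term containing $H$ has a favourable sign, so $\|\nabla V\|_{L^2(Q_{\ell/2})}\le C|Q_\ell|^{1/2}[V]_\ell$. Integrating in $z$ from $-L$, we obtain
$$\|V\|_{L^2(Q_{\ell/2}\cap\{z<L\})}\le C|Q_\ell|^{1/2}\big(L[V]_\ell+\epsilon\big).$$
In the integral defining $d_\ell$, the part $|z|\le L$ is at most $CL^{3/2}$ times this norm. The part $|z|\ge L$ is at most $C\ell^{3/2}\epsilon|Q_\ell|^{1/2}$. Hence $d_\ell\le C\ell^{-1/2}L^{5/2}[V]_\ell+C\ell\epsilon$, and $L^{5/2}\le\ell^{1/8}$. ∎

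**Proposition 2.** *For each $K$ there are $E_*,C>0$ with the following property. Let $Y$ solve (8) in $Q_\ell$, with $|Y|\le Ke^{\lambda z}$. Suppose that $E:=[Y-\kappa z_+]_\ell\le E_*$ for some $|\kappa|\le1$. Then*
$$|Y-\kappa z_+|\le C(1+Ez_+)\qquad\text{in }Q_{\ell/64}.$$

*Proof.* The estimate is trivial where $z\le1$, so we may assume $\ell>64$. We use the following consequence of (I1). If $4\le r\le\ell$ and $[Y]_r$ is bounded by a constant, then
$$|Y|\le Cr^{n+1}\quad\text{and}\quad |F(Y)|\le Cr^{3n+3}e^{-2\lambda z}\qquad\text{in }Q_{r/2}.\tag{21}$$

*Step 1: a bound at all scales.* If $r\ge4$ and $[Y]_r\le2$, then (21) and Lemma 5 with $L=r^{1/20}$ give $d_r\le Cr^{-1/3}$. Let $\ell_j=q^j\ell$. If $\ell_j\ge4$ and $[Y]_{\ell_i}\le2$ for all $i<j$, Lemma 4 gives
$$[Y-\kappa z_+]_{\ell_j}\le C\big(E+\ell_j^{-1/3}\big).$$
The right side is at most $1$ if $E_*$ is small and $\ell_j$ exceeds a suitable constant $\ell_*$. By induction, $[Y]_{\ell_j}\le2$ whenever $\ell_j\ge\ell_*$. On smaller cylinders we use $|Y|\le Ke^{\lambda z}$. Thus $[Y]_r\le C$ for $1\le r\le\ell$.

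*Step 2: a pointwise bound.* Let $1\le z\le\ell/4$. Apply (21) with $r=4z$, and then (I2) on the cylinder of radius $z/2$ centred at $(0,z\omega)$. This gives
$$|Y(0,z\omega)-\kappa z|\le Cz\,[Y-\kappa z_+]_{4z}+C .\tag{22}$$
In particular $|Y(0,z\omega)|\le Cz$.

The hypotheses are invariant under translations in $t$ and $y$. After decreasing $E_*$, we can repeat both steps on the cylinder of radius $\ell/2$ centred at any point of $Q_{\ell/2}\cap\{z=0\}$. Hence $|Y|\le C(1+z_+)$ in $Q_{\ell/8}$.

*Step 3: the sharp error.* We now have $|Y|\mathbf 1_{z<0}+|F(Y)|\le Ce^{-\lambda|z|}$ in $Q_{\ell/8}$. Consider a cylinder of radius $r\in[1,\ell/16]$ centred at a point of $Q_{\ell/16}\cap\{z=0\}$. Directly from the definition, its defect satisfies $d_r\le C/r$. Lemma 4, started at the radius $\ell/16$, gives $[Y-\kappa z_+]_r\le C(E+1/r)$ on these cylinders. Inserting this in the translates of (22) completes the proof. ∎

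## 5 Proof of Theorem 1 and Corollary 1

Constants may now depend on $A_0$, but not on $\omega$. We first verify the hypothesis of Proposition 2 slightly below the diffusive scale.

**Lemma 6.** *There is $b\in(0,1/8)$ such that, for $\ell=t^{1/2-b}$ and all large $t$,*
$$\big[U(t+\cdot,\cdot)-\mu t^{-n}z_+\big]_{2\ell}\le Ct^{-n-2b}.\tag{23}$$

*Proof.* Let
$$G(\tau,w)=-2M\,\partial_z\Gamma(\tau,w)=\mu\tau^{-n}ze^{-|w|^2/4D\tau},\qquad \hat G=-2iM\xi_1e^{-D|\xi|^2\tau}.$$
By (16), every $f$ satisfies
$$\Big|\widehat{f^o}(\xi)+2i\xi_1\int zf\Big|\le C|\xi|^{41/40}\int|w|^{41/40}|f| .$$
The last integral is bounded for $f=U(0)$, by (10). It is at most $Cs^n$ for $f=F$, by (13).

Split the time integral in (17) at $t_1=t^{1/(640n)}$. On $[0,t_1]$ use the estimate just stated, and beyond $t_1$ use (18). In view of (19), for $\tau\in[t/2,t]$ and $|\xi|\le t^{-1/4}$ we get
$$|\widehat{U^o}(\tau,\xi)-\hat G(\tau,\xi)|\le C|\xi|\big(|\xi|^{1/40}t_1^{2n}+|\xi|^2t_1+t_1^{-1/5}\big)\le C|\xi|\,t^{-\gamma_0},\qquad \gamma_0=\frac1{3200n}.$$

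Put $a=\gamma_0/(n+1)$ and $r=t^{-1/2+a}$. The frequencies $|\xi|\le r$ contribute at most $Cr^{2n}t^{-2\gamma_0}=Ct^{-n-2a}$ to $\|U^o(\tau)-G(\tau)\|^2$. For $|\xi|>r$, the contribution of $G$ is smaller than any power of $t$, and that of $U^o$ is at most $Cr^{-2}\|\nabla U\|^2$. By (11) and (18), $\int_{t/2}^t\|\nabla U\|^2\le Ct^{-n}$. Using also (14) and (16), we conclude that
$$\int_{t/2}^t\|U(\tau)-\mathbf 1_{z>0}G(\tau)\|^2\,d\tau\le Ct^{1-n-2a}.$$

On the cylinder in (23) we have $|G-\mu t^{-n}z|\le Ct^{-n-2b}|z|$. Since $|Q_{2\ell}|=C\ell^{2n}$, the left side of (23) is at most
$$C\ell^{-n-1}t^{(1-n)/2-a}+Ct^{-n-2b}=Ct^{-n-a+(n+1)b}+Ct^{-n-2b}.$$
Take $b=a/(n+3)$. ∎

*Proof of Theorem 1.* For $\sigma\in\mathbb C\setminus\{0\}$, put $\zeta=\lambda^{-1}\ln|\sigma|$ and
$$Y(\tau,w)=\sigma^{-1}U(t+\tau,w+\zeta\omega),\qquad \kappa=\mu t^{-n}/\sigma .\tag{24}$$
Then $Y$ solves (8) and $|Y|\le Ke^{\lambda z}$, with the same constant $K$. If $|\zeta|\le C\ln t$, Lemma 6 gives
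$$E=[Y-\kappa z_+]_\ell\le C|\sigma|^{-1}t^{-n-2b}+C|\kappa|\,\ell^{-1}\ln t .\tag{25}$$

For $\omega\in\Sigma$ choose $\sigma=\mu t^{-n}$. Then $\kappa=1$ and $ct+\zeta=m(t,\omega)$. Also $E\le Ct^{-2b}$, because $|\mu|$ is bounded below on $\Sigma$. Since $\sigma e^{-\nu\zeta+i\alpha t}=e^{i\phi(t,\omega)}$, Definition 1 gives
$$A(t,m(t,\omega)\omega+w)=e^{i\phi(t,\omega)-\nu z}\,Y(0,w).\tag{26}$$
Proposition 2 now yields (4) with $\gamma=b$. ∎

*Proof of Corollary 1.* **A.** By (4), for $0\le z\le t^\gamma$,
$$(z-C)e^{-\lambda z}\le|A(t,(m+z)\omega)|\le(z+C)e^{-\lambda z}.$$
For $z\ge t^\gamma$, (12) gives $|A(t,(m+z)\omega)|\le Ct^ne^{-\lambda t^\gamma}$, which tends to $0$. The larger roots of $(z\pm C)e^{-\lambda z}=\theta$ equal $z_\theta+O(1/z_\theta)$. This proves (5).

**B.** For arbitrary $\omega$, choose $\sigma=(|\mu|+t^{-b})t^{-n}$ in (24). Then $|\kappa|\le1$, and $E\le Ct^{-b}$ by (25). Proposition 2 gives
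$$|A(t,(ct+\zeta+z)\omega)|\le C(1+z)e^{-\lambda z},\qquad 0\le z\le t^b.$$
Larger $z$ are again covered by (12), and (6) follows. ∎

## 6 Proof of Theorem 3

For $|\beta|\le\sqrt3$, differences of solutions are also dominated by the linearisation at $0$, as in [25]. Indeed, the derivative of $u\mapsto(1+i\beta)|u|^2u$ in the direction $v$ satisfies
$$\operatorname{Re}\big((1+i\beta)(2|u|^2v+u^2\bar v)\bar v\big)\ge\big(2-\sqrt{1+\beta^2}\big)|u|^2|v|^2\ge0 .$$
This gives the familiar inequality $\operatorname{Re}\big((F(Y_1)-F(Y_2))\overline{(Y_1-Y_2)}\big)\ge0$.

**Lemma 7.** *If $|\beta|\le\sqrt3$, equation (8) has at most one solution $Y$ on $(-\infty,0]\times\mathbb R^N$ for which both $e^{-\lambda z}Y$ and $Y-z_+$ are bounded.*

*Proof.* Let $Y_1,Y_2$ be two such solutions, and put $V=Y_1-Y_2$ and $H=F(Y_1)-F(Y_2)$. Then
$$|V|\le C,\qquad |H|\le C|V|,\qquad \operatorname{Re}(H\bar V)\ge0,\qquad |V|\mathbf 1_{z<0}+|H|\le Ce^{-\lambda|z|}.$$
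Take $\ell_0$ large and $L=3\lambda^{-1}\ln\ell_0$. Let $J$ be the last index with $\ell_J=q^J\ell_0\ge L^{20}$. For $j\le J$, Lemma 5 applies at the scale $\ell_j$ with $\epsilon=C\ell_0^{-3}$.

Put $B=\max_{j\le J}[V]_{\ell_j}$. Since $[V]_{\ell_0}\le C/\ell_0$, Lemma 4 with $\kappa=0$ gives
$$B\le C\big(\ell_0^{-1}+L^{-20/3}B+\ell_0^{-2}\big).$$
Hence $B\le C/\ell_0$ for large $\ell_0$, and
$$\|V\|_{L^2(Q_{\ell_J})}\le CL^{20(n+1)}/\ell_0\to0\qquad\text{as }\ell_0\to\infty .$$
As $\ell_J\to\infty$, we conclude that $V=0$. ∎

*Proof of Theorem 3.* Take $t_j\to\infty$ and $\omega_j\in\Sigma$. Let $Y_j$ be the corresponding functions (24) with $\sigma=\mu t^{-n}$, written in orthonormal coordinates with first axis $\omega_j$. By (9) and interior estimates, this sequence is precompact for locally uniform convergence on $(-\infty,0]\times\mathbb R^N$. By Proposition 2, every limit point satisfies the hypotheses of Lemma 7.

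So there is exactly one limit point, and it does not depend on $A_0$. It exists because Theorem 2 provides data with $M\ne0$. Its translates in $y$, and its backward translates in time, satisfy the same hypotheses. It is therefore a function $\Psi(z)$ of $z$ alone. By Lemma 7 with $N=1$, $\Psi$ does not depend on the dimension either.

The function $\Phi(z)=e^{-\nu z}\Psi(z)$ has the stated properties, and (26) gives the convergence. ∎

## References

1. Aranson, I.S., Kramer, L.: The world of the complex Ginzburg–Landau equation. *Rev. Mod. Phys.* **74**, 99–143 (2002)
2. Armstrong, S.N., Smart, C.K.: Quantitative stochastic homogenization of convex integral functionals. *Ann. Sci. Éc. Norm. Supér.* **49**, 423–481 (2016)
3. Avery, M.: Front selection in reaction–diffusion systems via diffusive normal forms. *Arch. Ration. Mech. Anal.* **248** (2024)
4. Avery, M., Carter, P., de Rijk, B.: Selection of pushed pattern-forming fronts in the FitzHugh–Nagumo system. arXiv:2603.24851 (2026)
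5. Avery, M., Holzer, M., Scheel, A.: Selection mechanisms in front invasion. arXiv:2512.07764 (2025)
6. Avery, M., Scheel, A.: Universal selection of pulled fronts. *Commun. Am. Math. Soc.* **2**, 172–231 (2022)
7. Avellaneda, M., Lin, F.-H.: Compactness methods in the theory of homogenization. *Comm. Pure Appl. Math.* **40**, 803–847 (1987)
8. Bouin, E., Henderson, C., Ryzhik, L.: The Bramson delay in the non-local Fisher–KPP equation. *Ann. Inst. H. Poincaré Anal. Non Linéaire* **37**, 51–77 (2020)
9. Bramson, M.: Convergence of solutions of the Kolmogorov equation to travelling waves. *Mem. Am. Math. Soc.* **44**, no. 285 (1983)
10. Bricmont, J., Kupiainen, A.: Stability of moving fronts in the Ginzburg–Landau equation. *Comm. Math. Phys.* **159**, 287–318 (1994)
11. Collet, P., Eckmann, J.-P.: A rigorous upper bound on the propagation speed for the Swift–Hohenberg and related equations. *J. Stat. Phys.* **108**, 1107–1124 (2002)
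12. Dee, G., Langer, J.S.: Propagating pattern selection. *Phys. Rev. Lett.* **50**, 383–386 (1983)
13. Doering, C.R., Gibbon, J.D., Levermore, C.D.: Weak and strong solutions of the complex Ginzburg–Landau equation. *Physica D* **71**, 285–318 (1994)
14. Ebert, U., Spruijt, W., van Saarloos, W.: Pattern forming pulled fronts: bounds and universal convergence. *Physica D* **199**, 13–32 (2004)
15. Eckmann, J.-P., Wayne, C.E.: The nonlinear stability of front solutions for parabolic partial differential equations. *Comm. Math. Phys.* **161**, 323–334 (1994)
16. Friedman, A.: *Partial Differential Equations of Parabolic Type.* Prentice-Hall, Englewood Cliffs (1964)
17. Gärtner, J.: Location of wave fronts for the multi-dimensional K-P-P equation and Brownian first exit densities. *Math. Nachr.* **105**, 317–351 (1982)
18. Ginibre, J., Velo, G.: The Cauchy problem in local spaces for the complex Ginzburg–Landau equation. II. Contraction methods. *Comm. Math. Phys.* **187**, 45–79 (1997)
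19. Hamel, F., Nolen, J., Roquejoffre, J.-M., Ryzhik, L.: A short proof of the logarithmic Bramson correction in Fisher–KPP equations. *Netw. Heterog. Media* **8**, 275–289 (2013)
20. Nash, J.: Continuity of solutions of parabolic and elliptic equations. *Am. J. Math.* **80**, 931–954 (1958)
21. Nozaki, K., Bekki, N.: Pattern selection and spatiotemporal transition to chaos in the Ginzburg–Landau equation. *Phys. Rev. Lett.* **51**, 2171–2174 (1983)
22. Roquejoffre, J.-M., Rossi, L., Roussier-Michon, V.: Sharp large time behaviour in $N$-dimensional Fisher–KPP equations. *Discrete Contin. Dyn. Syst.* **39**, 7265–7290 (2019)
23. van Saarloos, W.: Front propagation into unstable states. *Phys. Rep.* **386**, 29–222 (2003)
24. Schonbek, M.E.: $L^2$ decay for weak solutions of the Navier–Stokes equations. *Arch. Ration. Mech. Anal.* **88**, 209–222 (1985)
25. Solar, A., Trofimchuk, S.: Speed selection and stability of wavefronts for delayed monostable reaction-diffusion equations. arXiv preprint (2014); *J. Dynam. Differ. Equ.* **28**, 1265–1292 (2016)
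26. Storm, C., Spruijt, W., Ebert, U., van Saarloos, W.: Universal algebraic relaxation of velocity and phase in pulled fronts generating periodic or chaotic states. *Phys. Rev. E* **61**, R6063–R6066 (2000)
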